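\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\C{{\mathbf C}}
\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\ii{{\rm i}}
\def\Im{{\rm Im}\,}
\def\stat#1{\medskip\noindent{\bf #1}}
\def\pf{\medskip\noindent{\it Proof}. }

\begin{document}

\begin{center}
{\Large\bf Multiple fibers of holomorphic Lagrangian fibrations\\ in arbitrary codimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We bound the multiplicities of the components of all fibers of a K\"ahler Lagrangian fibration over a smooth base, allowing symplectic singularities in the total space. Over a general point of a subvariety of codimension $c=1,2,3,4$, the optimal bound is $6$, $96$, $1296$, $155520$. For every $c$ it lies between $6^c c!$ and $(8c)^c$. We also remove the Fujiki class assumption from the classification of Hwang and Oguiso in codimension one.
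\end{abstract}

\section{Introduction}

All spaces in this paper are complex analytic. A {\it symplectic variety} is a normal space $M$ of dimension $2d$ with a holomorphic symplectic form $\sigma$ on $M_{\rm reg}$ that extends holomorphically to a resolution $\tilde M$. Let $f:M\to B$ be a proper surjection with connected fibers onto a manifold of dimension $d$, whose general fiber is a torus in $M_{\rm reg}$. We call $f$ a {\it Lagrangian fibration} if all its fibers are Lagrangian. This means that each of their components has dimension $d$ and meets $M_{\rm reg}$, and that $\sigma$ pulls back to zero on every manifold mapping into a fiber of $\tilde M\to B$. For smooth $M$ this is the usual notion. The multiplicity of a component of $f^{-1}(b)$ is its coefficient in the cycle of the scheme theoretic fiber. The multiplicity of the fiber is the greatest common divisor of these numbers.

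For smooth $M$, the fibers over general points of a divisor are well understood. Assuming that the components of the fibers are of Fujiki class, Hwang and Oguiso [HO1], [HO2] proved that such a fiber has multiplicity at most $6$, and they listed the values that occur for each type of characteristic cycle. The projective case was studied by Matsushita [Ma2] and, for more general abelian fibrations, by Kim [Ki]. A compact hyperk\"ahler manifold fibered over ${\bf P}_d$ has no multiple fibers in codimension one [KOS], [KV], but it may have them in higher codimension [He]. In higher codimension, multiplicities have been computed in particular systems, mostly with the help of a $\C^*$-action; see [HH], [MZ].

We ask what replaces the number $6$ in higher codimension, when no symmetry is assumed.

\stat{Theorem 1.1 (Main Theorem)} {\it Let $f:M\to B$ be a Lagrangian fibration of a K\"ahler symplectic variety of dimension $2d$. Let $b$ be a general point of an irreducible subvariety $S\subset B$ of codimension $c\ge1$, and let $m$ be the multiplicity of any component of $f^{-1}(b)$.

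(i) If $c=1,2,3,4$, then $m\le 6,\ 96,\ 1296,\ 155520$, respectively.

(ii) For every $c$, we have $m<(8c)^c$.

\noindent In particular, the same bounds hold for the multiplicity of $f^{-1}(b)$. Moreover, for each $d\ge c$, the values in (i) are multiplicities of irreducible fibers, and so is $6^c c!$, which exceeds $(2c)^c$.}

\medskip
Since $S$ may be a point, the theorem applies to every fiber. It gives the optimal bound for all fibers when $\dim M\le 8$, and the optimal bound up to an exponential factor in general. The extremal irreducible fibers lie in varieties with quotient singularities, but a component of multiplicity $6^c c!$ occurs with $M$ smooth as well. We do not determine the exact maximum for $c\ge5$; see Remark 7.3.

In codimension one, no hypothesis of K\"ahler type is needed.

\stat{Theorem 1.2} {\it Let $f:M\to B$ be a Lagrangian fibration of an arbitrary holomorphic symplectic manifold, and let $b$ be a general point of a component of the discriminant divisor. Then the normalization of each component of each fiber near $b$ is a compact K\"ahler manifold. Consequently, the classification {\rm [HO2, Theorem 1.1]} holds without the Fujiki class assumption.}

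\medskip
The main step toward Theorem 1.1 is Theorem 3.4, which may be useful elsewhere. It says that near any point of $B$ there are coordinates $u_i$ and rational weights $\Delta_i\ge1$ such that the action variables have the size of $\max|u_i|^{1/\Delta_i}$, up to logarithms. We prove it by constructing a holomorphic vector field which is an Euler field to leading order. We then show that $m\le\Delta_1\cdots\Delta_d$, and restrict the weights by the integrality of the monodromy.

The last two steps have precedents for systems with a $\C^*$-action, where the weights are given from the outset. Hausel and Hitchin [HH, Theorem 5.2] compute the multiplicities of very stable components of the nilpotent cone from the weights. Cyclotomic restrictions on the weights of scale invariant special K\"ahler geometries were found by Caorsi--Cecotti [CC] and Argyres--Martone [AM], and refined in [ACDMM]. They are the model for Section 5. The description of a tangent cone by a valuation goes back to Donaldson--Sun [DS], though we do not use their results.

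\section{Review of action variables with some complements}

In Sections 2--5, $\kappa$ is a K\"ahler form on $M$, and $B$ is a coordinate ball of diameter less than $1$ around $b$, which we shrink when necessary. Fix a hypersurface $D\ni b$ such that $f$ is a smooth family of tori over $B^0=B\setminus D$. The symbols $\lesssim$ and $\asymp$ denote inequality and equality up to bounded positive factors.

We first recall the special K\"ahler structure of $B^0$; see [Fr]. The local system $H=R^1f_*\C$ on $B^0$ has an integral structure, a real polarization $Q$ defined by $\kappa$, and a Hodge subbundle ${\cal F}\subset H\otimes{\cal O}$. Contraction with $\sigma$ gives an isomorphism $\vartheta:TB^0\to{\cal F}$, which is closed as an $H$-valued $1$-form. The Hodge metric thus becomes a metric on $B^0$, with K\"ahler form
\begin{equation}\label{push}
\omega={\rm const}\cdot f_*(\sigma\wedge\bar\sigma\wedge\kappa^{d-1}).
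\end{equation}
Lengths of vectors and $1$-forms on $B^0$ refer to $\omega$. The bundle ${\cal F}$ is Griffiths semipositive, so $\log|\eta|$ is plurisubharmonic (psh) for every holomorphic $1$-form $\eta\ne0$.

\stat{Proposition 2.1} {\it If $\eta$ is a holomorphic $1$-form on $B$, then $|\eta|$ is bounded near $b$.}

\pf The vector field $X$ that is $\sigma$-dual to $f^*\eta$ extends to the normal space $M$, so $|X|_\kappa$ is locally bounded. On a smooth fiber, $X$ is translation invariant, and $|\eta|^2$ is a fixed multiple of its squared length for the flat metric cohomologous to $\kappa$. That squared length is the average of $|X|^2_\kappa$ over the fiber. $\Box$

\medskip
A {\it chart} is a holomorphic map $(U,0)\to(B,b)$ from a small polydisk with coordinates $x_1,\dots,x_k$, such that the preimage of $D$ is a union of coordinate hyperplanes and the pull-back of $H$ has unipotent monodromy. An {\it arc} is a germ $(\C,0)\to(B,b)$ not contained in $D$. Local monodromies are quasi-unipotent, so an arc becomes a chart after a base change.

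By the nilpotent orbit theorem [Sc], a chart has a multivalued flat real symplectic frame of $H$ in which ${\cal F}=\{(v,\tau v):v\in\C^d\}$, with
\begin{equation}\label{tau}
\tau=\sum_j\frac{\log x_j}{2\pi\ii}N_j+\tau_0(x),\qquad
G:=\Im\tau\asymp I+\sum_jL_jN_j .
\end{equation}
Here $\tau_0$ is holomorphic, the $N_j$ are real symmetric semipositive matrices, and $L_j=-\log|x_j|/2\pi$. The squared length of $(v,\tau v)$ is $v^*Gv$. A section $(v,v')$ has coordinates $(v,v'-\tau v)$ in a frame of the canonical extension of $H\otimes{\cal O}$.

A holomorphic $1$-form $\eta$ on $B$ is given in a chart by a row vector $P$, through $\eta(v,\tau v)=Pv$. Then $|\eta|^2=PG^{-1}P^*$. By Proposition 2.1 and (\ref{tau}), $P$ has at most logarithmic growth. Hence {\it $P$ is holomorphic on $U$}.

A {\it model} is a composition of blow-ups $\pi:Y\to B$ with $Y$ smooth, which is an isomorphism over $B^0$, such that $\pi^{-1}(D)$ has simple normal crossings and $\pi^{-1}(b)$ is a divisor. Fix a sufficiently divisible integer $e$. Near a point of $\pi^{-1}(b)$, extracting $e$-th roots of the equations of the components of $\pi^{-1}(D)$ gives a chart. We call these the {\it charts of $Y$}.

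\stat{Proposition 2.2} {\it There is a holomorphic section $a$ of $H\otimes{\cal O}$ on $B^0$ with $da=\vartheta$, such that in every chart
\begin{equation}\label{action}
a=(z,\tau z+\beta),\qquad d\beta=-(d\tau)z,
\end{equation}
where $z$ and $\beta$ are holomorphic on $U$ and vanish at $0$. In a chart of a model, their common zero set is the preimage of $b$.}

\pf In a chart, write $\vartheta=(\zeta,\tau\zeta)$, where $\zeta$ is a vector of single-valued closed holomorphic $1$-forms. Let $X$ be a resolution of the main component of $\tilde M\times_BU$. By (\ref{push}), the pull-back of $\omega$ is the direct image of a smooth form $\Omega$ on $X$, so it has locally finite mass. Since $G\gtrsim I$, the forms $\zeta$ are square integrable, hence holomorphic on $U$. Write $\zeta=dz$ with $z(0)=0$.

The form $(d\tau)z$ is closed because $\tau\,dz$ is. It has logarithmic poles, with residue $N_jz/2\pi\ii$ along $\{x_j=0\}$. This residue is constant, hence zero. So (\ref{action}) defines a holomorphic $\beta$ with $\beta(0)=0$, and $a=(z,\tau z+\beta)$ is a single-valued primitive of $\vartheta$.

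Suppose that $\{x_j=0\}$ maps to $b$. We claim that $z$ vanishes on it. This is clear for $k=1$. For $k\ge2$, let $\chi$ be a compactly supported positive $(k-2,k-2)$-form in the other variables. By the Poincar\'e--Lelong formula, as $\epsilon\to0$, the integral of $\omega\wedge\chi$ over $\{x_j=\epsilon\}$ tends to the integral of $\Omega\wedge\chi$ over the divisor of $x_j$ in $X$. The latter is zero because $f^{-1}(b)$ is Lagrangian. As $G\gtrsim I$, the form $dz$ restricts to zero on $\{x_j=0\}$, which proves the claim. By (\ref{action}), $\beta$ vanishes there too. Conversely, the germ $\{z=0\}$ maps to $b$, since $du=P\,dz$ with $P$ holomorphic for each function $u$ on $B$.

Now take the charts of a model. Each local primitive tends to zero radially, in flat frames, along every arc centered in its chart at a point over $b$. Two primitives differ by a flat section, so this property along one arc determines a primitive. Thus the local primitives descend and glue on a neighborhood of the compact set $\pi^{-1}(b)$. The resulting $a$ tends to zero along all arcs, so it agrees with the primitive constructed above in any chart. $\Box$

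\stat{Proposition 2.3} {\it There is a model $Y$ in each of whose charts
$$z=x^R\hat z,\qquad \beta=x^R\hat\beta,\qquad \hat z(0)\ne0,$$
with $\hat z,\hat\beta$ holomorphic and $x^R=\prod x_j^{R_j}$. We have $R_j>0$ exactly when $\{x_j=0\}$ maps to $b$. For every $j$,
\begin{equation}\label{res}
2\pi\ii R_j\hat\beta=-N_j\hat z\quad\mbox{on }\{x_j=0\}.
\end{equation}}

\pf Start with any model. The ideal $J=(z,\beta)$ is generated by the coordinates of $a$ in the canonical extension. It is therefore independent of the frame, and is generated by eigenfunctions of the deck group of the chart. The functions on the model whose pull-backs lie in $J^e$ form a coherent ideal, which contains the $e$-th powers of these generators and has zero set $\pi^{-1}(b)$. Principalize this ideal. In the new charts, $\|z\|+\|\beta\|\asymp|x^R|$ for a monomial $x^R$. Evaluating $d\beta=-(d\tau)z$ on $x_j\partial_j$ gives (\ref{res}). Since some $R_j$ is positive and $(\hat z(0),\hat\beta(0))\ne0$, it follows that $\hat z(0)\ne0$. $\Box$

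\medskip
Fix this model. We may assume that finitely many of its charts cover it. The function
$$K=z^*Gz+\Im(z^*\beta)$$
is a fixed multiple of $\ii Q(a,\bar a)$, so it is well defined on $B^0$. Differentiating with the help of (\ref{action}) gives
\begin{equation}\label{pot}
\ii\partial\bar\partial K=\omega,\qquad
\partial K=\Big(z^*G+\frac{\ii}{2}\beta^*\Big)dz,\qquad
|\partial K|^2=K+\frac14\beta^*G^{-1}\beta .
\end{equation}

\stat{Proposition 2.4} {\it In the charts of $Y$,
$$|x^R|^2\lesssim K\lesssim|x^R|^2\,\big|\log|x^R|\big|.$$
In particular, $K$ extends to a bounded psh function on $B$. For a large constant $C$, the function $\psi=\log K-C\log|\log K|$ also extends to a psh function near $b$.}

\pf If $R_j>0$, then (\ref{res}) gives $\Im(\hat z^*\hat\beta)=\hat z^*N_j\hat z/(2\pi R_j)+O(|x_j|)$. Since $\hat z^*G\hat z\gtrsim1$, we get $K\asymp|x^R|^2\,\hat z^*G\hat z$. If $R_j=0$, then $N_j\hat z=O(|x_j|)$, so $L_j\hat z^*N_j\hat z$ is bounded. Now (\ref{tau}) gives the bounds for $K$.

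At a given point, choose $j$ with $R_j>0$ and $L_j$ maximal, so that $L_j\asymp|\log K|$. By (\ref{tau}), $N_jG^{-1}N_j\lesssim N_j/L_j\lesssim G/L_j^2$. Hence (\ref{res}) gives $\beta^*G^{-1}\beta\lesssim K/L_j^2$, and
$$|\partial K|^2\le K\big(1+C_0|\log K|^{-2}\big)$$
for some $C_0$. Write $\psi=\chi(K)$. Since $\chi''<0$,
$$\ii\partial\bar\partial\psi\ge(\chi'+\chi''|\partial K|^2)\,\omega
\ge\frac{C-C_0+o(1)}{K|\log K|^2}\,\omega .$$
Take $C>\max(C_0,1)$. Both $K$ and $\psi$ are bounded above, so they extend across $D$. $\Box$

\section{Weighted coordinates}

Let $E$ be a component of $\pi^{-1}(b)$, given by $x_j=0$ in a chart of $Y$. Put $v_E={\rm ord}_{x_j}/R_j$. This is a divisorial valuation of ${\cal O}_{B,b}$. For a holomorphic $1$-form $\eta=P\,dz$ on $B$, let $v_E(\eta)\ge0$ be the least value of $v_E$ on the entries of $P$.

The Jacobian of $z$ does not vanish over $B^0$. Hence
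\begin{equation}\label{vol}
dz_1\wedge\dots\wedge dz_d=({\rm unit})\;x^A\,\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_d}{x_d},
\qquad A_j\ge\max(1,dR_j),
\end{equation}
because each $x_j\partial_jz$ is divisible by $x^R$. The volume form $\omega^d$ is the squared modulus of (\ref{vol}) times a factor comparable to $\det G$. Call $E$ {\it conical} if $A_j=dR_j$. These notions are determined by the growth of $K$, $|\eta|$ and $\omega^d$ along $E$, so they do not depend on the chart.

\stat{Proposition 3.1} {\it (1) At a general point of a conical component $\{x_1=0\}$, the matrix $x^{-R}(x_1\partial_1z,\partial_2z,\dots,\partial_dz)$ is holomorphic and invertible.

(2) Distinct conical components are disjoint.

(3) If $0\ne g\in{\cal O}_{B,b}$ and $g(b)=0$, then $v_E(g)\ge v_E(dg)+1$ for every component $E$, with equality if $E$ is conical.}

\pf Part (1) follows from (\ref{vol}). If two conical components met, then at a general point of their intersection the matrix $x^{-R}(x_1\partial_1z,x_2\partial_2z,\partial_3z,\dots)$ would be invertible. But its first two columns there are $R_1\hat z$ and $R_2\hat z$. This proves (2). The inequality in (3) follows from $x_j\partial_jg=P\,x_j\partial_jz$, and the equality from (1). $\Box$

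\stat{Proposition 3.2} {\it For every holomorphic $1$-form $\eta\ne0$ on $B$, the minimum of $v_E(\eta)$ over the components of $\pi^{-1}(b)$ is attained at a conical component. In particular, a conical component exists.}

\pf Suppose not. Then there are a component $E'$ and a number $\lambda>v_{E'}(\eta)$ such that $v_E(\eta)>\lambda$ for all conical $E$. We may assume that $|\eta|\le1$. For small $s>0$, consider the psh function on $B$ and the set
$$h_s=\frac{s}{|\log s|}\max\Big(\log\frac{|\eta|^2}{s^\lambda},\,0\Big),\qquad U_s=\{K<h_s\}.$$
Note that $0\le h_s\le\lambda s$. We estimate the volume of $U_s$ in two ways.

Choose $\delta>0$ small, and then $\epsilon>0$ smaller, so that in every chart
$$A_j/R_j+\delta v_E(\eta)>d+\delta\lambda+\epsilon$$
for each component $E=\{x_j=0\}$ of $\pi^{-1}(b)$. By (\ref{vol}) and Proposition 2.4, the function $|\eta|^{2\delta}K^{-d-\delta\lambda-\epsilon}$ is integrable for $\omega^d$. On $U_s$ we have $|\eta|^2>s^\lambda$ and $K<\lambda s$. Therefore
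\begin{equation}\label{small}
\int_{U_s}\omega^d\lesssim s^{d+\epsilon}.
\end{equation}

Next choose $\theta>1$ with $\theta v_{E'}(\eta)<\lambda$, and take a chart at a general point of $E'=\{x_1=0\}$. On the region $s^\theta<|x^R|^2<2s^\theta$ we have $K=o(s)$ and $h_s\ge2\nu s$, with a constant $\nu>0$. The Jacobian of the chart is a unit times a power of $x_1$. So the image of this region contains a closed Euclidean ball of radius $s^N$, with $N$ independent of $s$. Let $b_s$ be its center, and put
$$g_s(u)=\max\Big(\frac{\log\|u-b_s\|}{N|\log s|},\,-1\Big)\le0 .$$
The measure $(\ii\partial\bar\partial g_s)^d$ is supported on this ball and has mass comparable to $|\log s|^{-d}$. The set $U'_s=\{K<h_s+\nu sg_s\}$ contains the ball and is contained in $U_s$. It is relatively compact in $B$ by Proposition 2.4. The comparison principle for bounded psh functions [BT] gives
$$\frac{s^d}{|\log s|^d}\lesssim\int_{U'_s}\big(\ii\partial\bar\partial(h_s+\nu sg_s)\big)^d\le\int_{U'_s}(\ii\partial\bar\partial K)^d .$$
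Since $K$ is bounded, the last measure has no mass on $D$. This contradicts (\ref{small}). $\Box$

\stat{Proposition 3.3} {\it There is a holomorphic vector field $\xi$ on $B$ such that
\begin{equation}\label{euler}
v_E\big(\xi g-v_E(g)\,g\big)>v_E(g)
\end{equation}
for every conical $E$ and every nonzero formal function $g$ at $b$.}

\pf Let $E$ be conical. In coordinates on $Y$ adapted to $\pi^{-1}(D)$ with $E=\{y=0\}$, consider the field $v_E(y)\,y\partial_y$. In a chart with $E=\{x_1=0\}$, it becomes $R_1^{-1}x_1\partial_1$. For two systems of coordinates, these fields differ by $y$ times a field logarithmic along $\pi^{-1}(D)$. The conical components are disjoint, so we can patch all these fields by a partition of unity and cut them off. We get a smooth logarithmic field $\xi_0$ on $Y$. Locally, $\bar\partial\xi_0$ is $y$ times a smooth $(0,1)$-form with values in logarithmic fields, where $y$ is now an equation of the union of the conical components.

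Write $Y$ as the blow-up of an ideal $(g_1,\dots,g_l)$ with zeros in $D$, and put $\psi_1=\log\sum|g_k|^2+\|u\|^2$. Then $\omega_1=\ii\partial\bar\partial\psi_1$ extends from $B^0$ to a K\"ahler form on $Y$. Logarithmic fields have length $O(|x^R|)$, up to logarithmic factors. Measure the form part of $\bar\partial\xi_0$ by $\omega_1$ and the vector part by $\omega$. Then, up to logarithmic factors, the density of $|\bar\partial\xi_0|^2e^{-(d+1)\psi}\omega^d$ in a chart is at most
$$|y|^2\prod_j|x_j|^{2(A_j-dR_j)-2}.$$
Every exponent, counting the contribution of $y$, exceeds $-2$. Hence for small $\epsilon>0$,
$$\int_{B^0}|\bar\partial\xi_0|^2e^{-(d+1)\psi-\epsilon\psi_1}\omega^d<\infty .$$

We use two standard results [De, Chapters VII, VIII]. First, by Demailly--Skoda, $V\otimes\det V$ is Nakano semipositive if $V$ is Griffiths semipositive. Second, on a Stein $d$-fold with a K\"ahler form $\omega_1$, a $\bar\partial$-closed $L^2$ form of type $(d,1)$ with values in a bundle of Nakano curvature at least $\epsilon\omega_1$ is $\bar\partial$ of an $L^2$ form. Apply these on $B^0$ to $TB^0\otimes\det TB^0$, with the weight $e^{-(d+1)\psi-\epsilon\psi_1}$. The $(d,0)$-forms with values in this bundle are the vector fields. Since $\psi_1$ is bounded above, we obtain a field $\xi_1$ with
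$$\bar\partial\xi_1=\bar\partial\xi_0,\qquad\int_{B^0}|\xi_1|^2e^{-(d+1)\psi}\omega^d<\infty .$$
By Proposition 2.1, $\xi=\xi_0-\xi_1$ is square integrable for the Euclidean metric. So it extends holomorphically to $B$.

At a general point of a conical $E=\{x_1=0\}$, expand $\xi-R_1^{-1}x_1\partial_1$ in the frame $x_1\partial_1,\partial_2,\dots,\partial_d$. We have $e^{-\psi}\gtrsim|x^R|^{-2}$. Together with Proposition 3.1 (1), this shows that the coefficients are square integrable against $|x_1|^{-2}$. They are holomorphic off $E$, so they extend and vanish on $E$. This gives (\ref{euler}). $\Box$

\stat{Theorem 3.4} {\it There are coordinates $u_1,\dots,u_d$ centered at $b$ and rational numbers $\Delta_1,\dots,\Delta_d\ge1$ with the following property. If $r=\max_i|u_i|^{1/\Delta_i}$, then
$$r\asymp|x^R|\ \mbox{ in every chart of }Y,\qquad |du_i|\lesssim r^{\Delta_i-1}.$$
In particular, $r^2\lesssim K\lesssim r^2|\log r|$.}

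\medskip
We call the $\Delta_i$ the {\it weights} at $b$.

\pf Let $E$ be conical, and let ${\mathfrak m}$ be the maximal ideal of ${\cal O}={\cal O}_{B,b}$. By (\ref{euler}), $\xi$ preserves ${\mathfrak m}$ and the ideals ${\mathfrak a}_\lambda=\{v_E\ge\lambda\}$, and it acts on the graded pieces of this filtration by distinct scalars. So it is diagonalizable on each ${\cal O}/{\mathfrak a}_\lambda$. By Izumi's inequality $v_E\lesssim{\rm ord}_b$, every ${\mathfrak m}^k$ contains some ${\mathfrak a}_\lambda$. Thus $\xi$ is diagonalizable on every ${\cal O}/{\mathfrak m}^k$, and there are formal coordinates with $\xi u_i=\Delta_iu_i$.

By (\ref{euler}), an eigenfunction with eigenvalue $\lambda$ has valuation $\lambda$. Hence the $\Delta_i$ are positive rational numbers, and $v_E$ is the monomial valuation with $v_E(u_i)=\Delta_i$. This holds for every conical component with the same coordinates, so $E$ is the only one. Truncating the $u_i$ at high order, we may assume that they converge and that $v_E$ is still this monomial valuation.

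By Proposition 3.1 (3), $\Delta_i-1=v_E(du_i)\ge0$. By Proposition 3.2, $v_{E'}(du_i)\ge\Delta_i-1$ for every component $E'$, and so $v_{E'}(u_i)\ge\Delta_i$. Thus
$$|du_i|\lesssim|x^R|^{\Delta_i-1},\qquad r\lesssim|x^R| .$$

For the opposite inequality, let $\ell$ be a common denominator of the $\Delta_i$, and put $\Phi(t,s)=(s_1t^{\ell\Delta_1},\dots,s_dt^{\ell\Delta_d})$. The order of vanishing in $t$ induces $\ell v_E$. So near a general point of $\{t=0\}$ we have $\psi\circ\Phi=(\ell+o(1))\log|t|^2$. By Siu's decomposition theorem [De, Chapter III], $\psi\circ\Phi-\ell\log|t|^2$ is psh across $\{t=0\}$, hence locally bounded above. This gives $\psi\le\log r^2+O(1)$, and therefore
$$r/|x^R|\gtrsim\big|\log|x^R|\big|^{-C/2}.$$
For sufficiently divisible $N$, the $N$-th power of the left side is the largest modulus of the holomorphic functions $u_i^{N/\Delta_i}/x^{NR}$. If they all vanished at the origin, it would decay like a power along the diagonal, which is impossible. Hence $r\asymp|x^R|$. $\Box$

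\section{Multiplicity in terms of the weights}

\stat{Proposition 4.1} {\it Every component $V$ of $f^{-1}(b)$ has multiplicity $m\le\Delta_1\cdots\Delta_d$.}

\pf At a general point of $V$, choose Darboux coordinates $(q,p)$ with $\sigma=\sum dp_i\wedge dq_i$ and $V=\{p=0\}$. Near this point, the map $(q,f)$ is finite and flat of degree $m$. So $p_i$ satisfies its characteristic equation
\begin{equation}\label{char}
p_i^m+g_{i1}(q,u)\,p_i^{m-1}+\dots+g_{im}(q,u)=0,
\end{equation}
with holomorphic coefficients.

Let $\gamma(t)$ be an arc. After a base change, $\gamma$ lifts to a chart of $Y$. After another one, the fiber over $\gamma(t)$ consists, near a general value $q_0$ of $q$, of $m$ graphs $p=p(q,t)$ that are holomorphic in $(q,t)$ and satisfy $p(q,0)=0$. Indeed, near $(q_0,0)$ the covering of the $(q,t)$-space is branched only along $t=0$.

Write $r\circ\gamma\asymp|t|^\alpha$. By Theorem 3.4, $z$ has order $\alpha$ along $\gamma$, so $|\gamma'|^2\lesssim|t|^{2\alpha-2}|\log|t||$. On one of the graphs, the $1$-form $\eta=\vartheta(\gamma')$ is $\sum\partial_tp_i\,dq_i$. Now $|\gamma'|^2$ is a fixed multiple of the integral of $\ii\eta\wedge\bar\eta\wedge\kappa^{d-1}$ over the whole fiber, and $\kappa$ dominates a multiple of the Euclidean form in $q$. Integrating over a neighborhood of $q_0$, we obtain
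$$\int\|\partial_tp(q,t)\|^2\lesssim|t|^{2\alpha-2}\,\big|\log|t|\big| .$$
Hence $p(q,t)$ is divisible by $t^\alpha$, and $g_{ik}(q,\gamma(t))$ is divisible by $t^{k\alpha}$. The latter holds near $q_0$, so it holds for all $q$ by the identity theorem.

Let $W=\{q=0\}$. By (\ref{char}), we have $\|p\|\lesssim r\circ f$ along every curve germ through the origin of $W$ that is not contained in $f^{-1}(D)$. Let $N$ be sufficiently divisible. By the valuative criterion, ${\mathfrak m}_W^N$ lies in the integral closure of the ideal $(u_1^{N/\Delta_1},\dots,u_d^{N/\Delta_d}){\cal O}_W$. Comparing Samuel multiplicities gives $N^d\ge m\prod_i(N/\Delta_i)$. $\Box$

\section{Possible values of the weights}

Let $S\subset B$ be irreducible of codimension $c$. We first say which points of $S$ are general. Locally, enlarge $D$ to contain $S$. Choose a modification $Y_0\to B$ with $Y_0$ smooth, which is an isomorphism over $B^0$, such that the preimage of $D$ has simple normal crossings and the preimage of $S$ is a divisor. We assume that $S$ is smooth at $b$ and that, over a neighborhood of $b$, the strata lying over $S$ map submersively to $S$. This excludes a nowhere dense analytic subset of $S$. It is no condition if $S$ is a point.

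\stat{Proposition 5.1} {\it Let $\gamma(t)$ be an arc and $\theta\in\Q$. Suppose that $\xi_1,\dots,\xi_k$ are holomorphic sections of $\gamma^*TB$ such that every nontrivial constant linear combination has length $|t|^{\theta+o(1)}$. Then $e^{2\pi\ii\theta}$ is an eigenvalue of the monodromy of $\gamma^*H$ of multiplicity at least $k$, and at least $2k$ if $\theta=0$.}

\pf Make a base change $t=x^e$ giving a chart, with $e\theta\in\Z$. By (\ref{tau}), the sections $x^{-e\theta}\vartheta(\xi_i)$ extend, and their values in the central fiber ${\cal F}_0$ of the extended Hodge bundle are independent. A generator of the deck group acts on the central fiber of the canonical extension as the semisimple part of the monodromy. It multiplies these $k$ vectors by $e^{\pm2\pi\ii\theta}$, with a common sign. The quotient by ${\cal F}_0$ is dual to ${\cal F}_0$ through $Q$, so it contains the inverse eigenvalue at least $k$ times. $\Box$

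\medskip
Let $n_i$ be the numerator of $\Delta_i$ in lowest terms, and let $\varphi$ be Euler's function.

\stat{Proposition 5.2} {\it At least $d-c$ of the weights are equal to $1$. For every $n\ge2$,
$$\#\{i:\ n\mbox{ divides }n_i\}\le 2c/\varphi(n).$$}

\pf Choose functions $s_1,\dots,s_{d-c}$ on $B$ that restrict to coordinates on $S$ centered at $b$. At a point of $Y_0$ over $b$, these functions and the equations of the boundary components are part of a coordinate system. Along any arc through that point, the fields $\partial/\partial s_j$ have length $O(|\log|t||^{1/2})$, by Proposition 2.2. They are dual to the forms $ds_j$, which have bounded length. So all nontrivial constant combinations of the $\partial/\partial s_j$, and of the $ds_j$, have length $|t|^{o(1)}$.

This has two consequences. First, by Proposition 5.1, the monodromy along any arc has at most $2c$ eigenvalues different from $1$. Second, no nontrivial combination of the $ds_j(b)$ lies in the span of the $du_i(b)$ with $\Delta_i>1$. Otherwise, by Theorem 3.4, the corresponding form would have length $O(r^\epsilon)$ for some $\epsilon>0$. This proves the first assertion.

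Let $I=\{i: n\mid n_i\}$ be nonempty. Put $\theta=l/n$, where $l$ is the product of the denominators of the $\Delta_i$ with $i\in I$. Then $l$ is prime to $n$, and $\theta\Delta_i\in\Z$ for $i\in I$. For large $N$, consider the family of arcs
$$u_i=w_it^{\theta\Delta_i}\quad(i\in I),\qquad u_j=w_jt^N\quad(j\notin I),$$
with $w$ near a general point of $\C^d$. After a base change in $t$, it lifts to a chart of $Y$. Since $r\asymp|t|^\theta$, the vector $z$ is divisible by $t^\theta$. So the fields $\xi_i=\partial/\partial w_i$, $i\in I$, have length at most $|t|^{\theta+o(1)}$. On the other hand, for $i,j\in I$ we have $du_j(\xi_i)=\delta_{ij}t^{\theta\Delta_j}$ and $|du_j|\lesssim|t|^{\theta\Delta_j-\theta}$. So every nontrivial combination of the $\xi_i$ has length $\gtrsim|t|^\theta$.

By Proposition 5.1, a primitive $n$-th root of unity is an eigenvalue of multiplicity at least $|I|$. The monodromy is integral, so the same holds for its conjugates. Hence $|I|\,\varphi(n)\le2c$. $\Box$

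\medskip
For the exact bounds we also need congruences between the weights. These are to be read off along a coordinate axis. The axis may lie in $D$, and the next proposition deals with this difficulty.

Suppose that $\Delta_1=n\ge2$ is an integer. Let $\ell$ be a common denominator of the weights. On a small polydisk ${\cal U}$ with coordinates $t,s_2,\dots,s_d$, define
$$\Phi(t,s)=(t^{\ell n},\,s_2t^{\ell\Delta_2},\dots,s_dt^{\ell\Delta_d}),\qquad{\cal U}^0=\Phi^{-1}(B^0).$$
Then $r\circ\Phi=|t|^\ell$. The map $\Phi$ is invariant under the action of $\mu_{\ell n}$ given by $\zeta\cdot(t,s_j)=(\zeta t,\zeta^{-\ell\Delta_j}s_j)$.

\stat{Proposition 5.3} {\it After shrinking ${\cal U}$, there is a flat section $h\ne0$ of $\Phi^*H$ on ${\cal U}^0$ with $\zeta^*h=\zeta^{-\ell}h$ for all $\zeta\in\mu_{\ell n}$.}

\pf Choose an equivariant modification $Y'\to{\cal U}$ with $Y'$ smooth, which is an isomorphism over ${\cal U}^0$, such that the boundary has simple normal crossings, the fiber $Z$ over $0$ is a divisor, and $Y'\to B$ lifts to $Y$. The divisor $Z$ is compact and connected. Extracting roots gives charts at the points of $Z$. By Theorem 3.4, their coordinates can be chosen so that $t^\ell=x^R$, $z=x^R\hat z$ and $\beta=x^R\hat\beta$, with $\hat z(0)\ne0$. Equation (\ref{res}) holds as before. All limits below are taken in flat frames, along rays transversal to $Z$ at general points.

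On a component $\{x_j=0\}$ of $Z$, we have
$$K_1:=\lim\frac{K}{|t|^{2\ell}\log|t|^{-\ell}}=\frac{\hat z^*N_j\hat z}{2\pi R_j}=\Im(\hat z^*\hat\beta).$$
So $K_1$ is a well defined continuous function on $Z$, psh on each component, and hence constant. Since $N_j$ is semipositive, $N_j\hat z$ is constant on $\{x_j=0\}$. Thus $\hat\beta$ is constant along $Z$ in each chart.

\medskip
(Case 1) $K_1>0$. By (\ref{res}), $a/(t^\ell\log t^\ell)$ tends to $(0,-\hat\beta(0))$. This is a nonzero flat section, invariant under the monodromy of the chart.

\medskip
(Case 2) $K_1=0$. Then $N_j\hat z$ and $\hat\beta$ vanish on each component $\{x_j=0\}$ of $Z$. Let $\tau'$ be the restriction of $\tau-N_j\log x_j/2\pi\ii$ to this component. Then
$$\lim a/t^\ell=(\hat z,\tau'\hat z),\qquad K_0:=\lim K/|t|^{2\ell}=\hat z^*(\Im\tau')\hat z .$$
By (\ref{res}), $N_k\hat z$ vanishes on $\{x_j=x_k=0\}$, so $K_0$ is bounded. By (\ref{action}), $(d\tau')\hat z=0$ on the component. As in (\ref{pot}), the Levi form of $K_0$ is therefore $d\hat z^*(\Im\tau')\,d\hat z$. Here we may add a large multiple of $N_j$ to $\Im\tau'$, which makes it positive definite. So $K_0$ is a bounded psh function on a Zariski open subset of a compact manifold. It is constant, and hence $d\hat z=0$ along $Z$.

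It follows that $a/t^\ell$ tends to the nonzero constant $(\hat z(0),\tau_0(0)\hat z(0))$. This flat section is invariant under the monodromy of the chart, since $N_k\hat z(0)=0$ for all $k$.

\medskip
In each case the local flat sections are limits of an expression independent of the chart. So they descend and glue on a neighborhood of $Z$, giving $h$. The transformation rule follows from $\zeta^*a=a$. $\Box$

\stat{Proposition 5.4} {\it Suppose that an integer $n\ge2$ is a weight. For every $k$ prime to $n$, some weight is an integer congruent to $1+k$ or $1-k$ modulo $n$.}

\pf Say $\Delta_1=n$. The flat sections of $\Phi^*H$ on ${\cal U}^0$ form a representation of $\mu_{\ell n}$ defined over $\Q$. By Proposition 5.3 and Galois conjugation, there is a flat section $h_k\ne0$ with character $\zeta^{\ell k}$. Put
$$g_+=Q(a,h_k),\qquad g_-=Q(a,\bar h_k).$$
These holomorphic functions have characters $\zeta^{\pm\ell k}$. The quotients $g_\pm/t^\ell$ have logarithmic growth in the charts of $Y'$, so they extend holomorphically to ${\cal U}$. The sum $|dg_+|^2+|dg_-|^2$ is a fixed multiple of the squared Hodge norm of $h_k$. By (\ref{tau}), it cannot decay like a power along an arc.

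Theorem 3.4 gives $|dt/t|\lesssim|t|^{-\ell}$ and $|ds_j|\lesssim|t|^{-\ell}$. If none of the monomials $t^\ell,t^\ell s_2,\dots,t^\ell s_d$ occurred in $g_+$ or $g_-$, we would get $|dg_\pm|\lesssim|t|+\|s\|$, a contradiction. These monomials have characters $\zeta^{\ell(1-\Delta_j)}$ for $j=1,\dots,d$. Hence $\ell(1-\Delta_j)\equiv\pm\ell k$ modulo $\ell n$ for some $j$. $\Box$

\stat{Proposition 5.5} {\it The product $\Pi=\Delta_1\cdots\Delta_d$ satisfies $\Pi<(8c)^c$. For $c=1,2,3,4$, it is at most $6,\ 96,\ 1296,\ 155520$, respectively.}

\pf Discard $d-c$ weights equal to $1$. By Proposition 5.2, $\varphi(n_i)\le2c$, and the number $k_p$ of numerators divisible by a prime $p$ is at most $\min(c,\,2c/(p-1))$. Hence
$$\Pi\le\prod_{i=1}^cn_i=\prod_{i=1}^c\varphi(n_i)\prod_p\Big(\frac p{p-1}\Big)^{k_p}
\le(2c)^c\,3^c\exp\Big(2c\sum_{p\ge5}\frac1{(p-1)^2}\Big).$$
Since $p\equiv\pm1$ modulo $6$, the sum is at most $\frac1{16}+\frac1{42}+\frac{\pi^2}{216}<0.14$. As $e^{0.28}<4/3$, we get $\Pi<(8c)^c$.

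For small $c$, note that a numerator $n$ with $\varphi(n)>c$ occurs at most once, and that a nonintegral weight is at most half of its numerator. We write $(n;k)$ for the condition in Proposition 5.4.

\medskip
($c=1$) The numerator is at most $6$.

\medskip
($c=2$) The weights are at most $12$. Those exceeding $8$ are among $10,12$, each at most once. So $\Pi>96$ forces the weights $12,10$, which violate $(12;5)$.

\medskip
($c=3$) The weights exceeding $9$ are among $10,12,14,18$, each at most once. If $18$ occurs, then by $(18;5)$ and $(18;7)$ the other two lie in $\{6,14\}$ and $\{8,12\}$. The value $14$ would violate $(14;5)$, so $\Pi\le18\cdot6\cdot12=1296$. If the largest weight is $14$, then by $(14;3)$ and $(14;5)$ the others lie in $\{4,12\}$ and $\{6,10\}$. The triple $14,12,10$ violates $(12;5)$, so $\Pi\le1008$. In the remaining case, $\Pi\le12\cdot10\cdot9=1080$.

\medskip
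($c=4$) The weights exceeding $15$ are among $16,18,20,24,30$, each at most once. If $30$ does not occur, then $\Pi\le24\cdot20\cdot18\cdot16=138240$. If it does, then by $(30;7)$, $(30;11)$ and $(30;13)$ the other three lie in $\{8,24\}$, $\{12,20\}$ and $\{14,18\}$. If both $24$ and $20$ occurred, the last weight would be $18$ by $(24;7)$ and $14$ by $(24;11)$. Hence
$$\Pi\le\max(30\cdot24\cdot12\cdot18,\ 30\cdot8\cdot20\cdot18)=155520.\quad\Box$$

Propositions 4.1 and 5.5 give the bounds in Theorem 1.1. The examples attaining them are in Section 7.

\section{Multiplicity in the non-K\"ahler case}

This section proves Theorem 1.2 and is independent of the preceding ones. We use the action of $T=\C^{d-1}$ and the characteristic foliation introduced in [HO1]. The additional observation is that these two structures force the K\"ahler property.

\stat{Proposition 6.1} {\it Let $V$ be a compact connected complex manifold of dimension $d$ with a locally free holomorphic $T$-action. Suppose that there is a $T$-invariant holomorphic line subbundle $L\subset TV$ complementary to the orbits. Then $V$ is K\"ahler.}

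\pf Consider the $1$-forms that vanish on $L$ and are dual to the generators of the action. They are closed, because the generators commute and preserve $L$. On the universal cover, their primitives give a $T$-equivariant submersion to $T$. So the universal cover is $T\times C$ for a simply connected Riemann surface $C$, and the deck group $\Gamma$ lies in $T\times{\rm Aut}(C)$.

If $C$ is the disk, the product of a flat metric and the Poincar\'e metric descends to $V$.

If $C={\bf P}_1$, every automorphism of $C$ has a fixed point, so $\Gamma$ embeds in $T$ as a lattice. Then $V$ is a ${\bf P}_1$-bundle over a torus. Its relative anticanonical bundle is relatively ample, so $V$ is K\"ahler.

If $C=\C$, a flat metric descends unless some $\gamma\in\Gamma$ acts on $C$ with a multiplier $\lambda$ such that $|\lambda|\ne1$. Suppose that such a $\gamma$ exists. The commutator subgroup of $\Gamma$ acts trivially on $T$. It is a discrete group of translations of $C$ stable under multiplication by $\lambda^{\pm1}$, so it is trivial. Thus $\Gamma$ is abelian and preserves the fixed point of $\gamma$ in $C$. Then $V$ is the total space of a line bundle, contrary to compactness. $\Box$

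\medskip\noindent
{\it Proof of Theorem 1.2}. Near $b$, we may assume that the discriminant is a smooth hypersurface $D$. The fibers off $D$ are tori. Let $s_1,\dots,s_{d-1}$ be functions on $B$ restricting to coordinates on $D$, and let $X_i$ be their Hamiltonian vector fields on $M$. By generic smoothness applied to a stratification of $f^{-1}(D)$, the $X_i$ are pointwise independent along $f^{-1}(D)$ near the general point $b$. They generate a locally free $T$-action there, which preserves the fibers.

The action lifts to the normalization $X$ of $f^{-1}(D)_{\rm red}$. The singular locus of $X$ is $T$-invariant and has dimension at most $2d-3$, so its image in $D$ has dimension at most $d-2$. Since $b$ is general, we may therefore assume that $X\to D$ is a submersion of manifolds. We may also assume that the nonnormal locus of $f^{-1}(D)_{\rm red}$ contains no component of a fiber. The connected components $V$ of the fibers of $X\to D$ are then the normalizations of the components of the fibers of $f$ over $D$.

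On $X$, the contractions of $\sigma$ with the $X_i$ are the pointwise independent forms $ds_i$, and $\sigma(X_i,X_j)=0$. So $\sigma$ has rank $2d-2$ everywhere on $X$. Its kernel $L$ is a $T$-invariant line bundle meeting the span of the $X_i$ trivially. It is annihilated by the $ds_i$, so it is tangent to each $V$. By Proposition 6.1, $V$ is K\"ahler. The hypothesis of [HO2, Theorem 1.1] thus holds over a neighborhood of $b$. $\Box$

\section{Explicit examples of large multiplicity}

It suffices to construct the examples for $d=c$. For larger $d$, take the product with $d-c$ copies of $E\times\C\to\C$, where $E$ is an elliptic curve. Both constructions below are well known.

\stat{Example 7.1 (Irreducible fibers)}

Let $\Gamma$ be a finite group generated by complex reflections of $V=\C^c$, which preserves a lattice $\Lambda\subset V^*$ of rank $2c$. Put $A=V^*/\Lambda$. The quotient $M=(A\times V)/\Gamma$ of $T^*A$ is a K\"ahler symplectic variety (see [Be]), and
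$$f:M\longrightarrow V/\Gamma\cong\C^c$$
is a Lagrangian fibration. Its fiber over $0$ is supported on $A/\Gamma$, so it is irreducible. The quotient map is unramified at a general point of $A\times\{0\}$. Hence the multiplicity of this fiber is the degree $|\Gamma|$ of $V\to V/\Gamma$.

We take the following groups from the Shephard--Todd list [LT]. Each is defined over an imaginary quadratic field, and so preserves a lattice. Here $\zeta_3=e^{2\pi\ii/3}$.
$$\begin{array}{c|c|c|c|c}
c&\Gamma&\mbox{field}&\mbox{degrees}&|\Gamma|\\ \hline
\mbox{any}&\mu_6\wr S_c&\Q(\zeta_3)&6,12,\dots,6c&6^c c!\\
2&G_8&\Q(\ii)&8,12&96\\
4&G_{32}&\Q(\zeta_3)&12,18,24,30&155520
\end{array}$$
The first row gives $6$ for $c=1$ and $1296$ for $c=3$. In general, $6^c c!>(6c/e)^c>(2c)^c$. This finishes the proof of Theorem 1.1.

\stat{Example 7.2 (Smooth total space)}

Let $X$ be the minimal resolution of the surface in Example 7.1 with $\Gamma=\mu_6$. It is a symplectic elliptic surface over $\C$ with a fiber of type $II^*$. The Hilbert scheme $X^{[c]}\to{\rm Sym}^c\C\cong\C^c$ is a Lagrangian fibration of a symplectic manifold (see [Ma1]). It resolves the variety $M$ attached to $\mu_6\wr S_c$, and the resolution is an isomorphism at a general point of $A/\Gamma$. So its fiber over $0$ has a component of multiplicity $6^c c!$.

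\stat{Remark 7.3} The results for $c\le4$ suggest that the optimal bound is always the largest order of a group $\Gamma$ as in Example 7.1. We have not proved this. For $c=5$, the tuple $(30,24,20,18,14)$ satisfies Propositions 5.2 and 5.4, and its product $10!$ exceeds $6^5\,5!$. So further restrictions on the weights would be needed. For smooth $M$, we do not know whether $96$ and $155520$ are attained by components, nor how large the greatest common divisor of the multiplicities can be when $c\ge2$.

\bigskip\noindent
{\bf References}

\medskip
[ACDMM] Argyres, P., Cecotti, S., Del Zotto, M., Martone, M., Moscrop, R.: Allowed Coulomb branch scaling dimensions of four-dimensional ${\cal N}=2$ SCFTs. arXiv:2409.03820.

[AM] Argyres, P., Martone, M.: Scaling dimensions of Coulomb branch operators of 4d ${\cal N}=2$ superconformal field theories. arXiv:1801.06554.

[Be] Beauville, A.: Symplectic singularities. Invent. Math. {\bf 139} (2000) 541--549.

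[BT] Bedford, E., Taylor, B. A.: A new capacity for plurisubharmonic functions. Acta Math. {\bf 149} (1982) 1--40.

[CC] Caorsi, M., Cecotti, S.: Geometric classification of 4d ${\cal N}=2$ SCFTs. arXiv:1801.04542.

[De] Demailly, J.-P.: {\it Complex analytic and differential geometry}. Online book, 2012.

[DS] Donaldson, S., Sun, S.: Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry, II. J. Differential Geom. {\bf 107} (2017) 327--371.

[Fr] Freed, D.: Special K\"ahler manifolds. Comm. Math. Phys. {\bf 203} (1999) 31--52.

[He] Hellmann, I.: The nilpotent cone in the Mukai system for rank 2 and genus 2. arXiv:1910.13127.

[HH] Hausel, T., Hitchin, N.: Very stable Higgs bundles, equivariant multiplicity and mirror symmetry. Invent. Math. {\bf 228} (2022) 893--989.

[HO1] Hwang, J.-M., Oguiso, K.: Characteristic foliation on the discriminant hypersurface of a holomorphic Lagrangian fibration. Amer. J. Math. {\bf 131} (2009) 981--1007.

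[HO2] Hwang, J.-M., Oguiso, K.: Multiple fibers of holomorphic Lagrangian fibrations. arXiv:0907.4869.

[Ki] Kim, Y.-J.: Kodaira-type classification of singular fibers of some minimal abelian fibrations. arXiv:2603.02347.

[KOS] Kim, Y.-J., Oguiso, K., Shinder, E.: Obstructions for codimension one multiple fibers of Lagrangian and Calabi--Yau fibrations. arXiv:2608.10102.

[KV] Kamenova, L., Verbitsky, M.: Lagrangian fibrations on hyperk\"ahler manifolds have no multiple fibers in codimension one. arXiv:2609.14804.

[LT] Lehrer, G. I., Taylor, D. E.: {\it Unitary reflection groups}. Cambridge University Press, 2009.

[Ma1] Matsushita, D.: Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds. Math. Res. Lett. {\bf 7} (2000) 389--391.

[Ma2] Matsushita, D.: A canonical bundle formula for projective Lagrangian fibrations. arXiv:0710.0122.

[MZ] Minets, A., \v{Z}ivanovi\'c, F.: Equivariant multiplicities and mirror symmetry for Hilbert schemes. arXiv:2602.14897.

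[Sc] Schmid, W.: Variation of Hodge structure: the singularities of the period mapping. Invent. Math. {\bf 22} (1973) 211--319.

\end{document}
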